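\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ol}{\overline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Spherical twists and the double coset problem in Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the double coset problem for parabolic subgroups in every Artin
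group of finite rank. The algorithm is uniform in the Coxeter matrix, and it
also computes generators for the intersection of two parabolic subgroups. We
encode a double coset as an orbit of spherical twists in a Calabi--Yau-$2$
category. Minimising the top cohomology reduces the orbit problem to a
subgroup of spherical type. For such a subgroup, we show that an orbit contains
only finitely many objects with cohomology in a given range of degrees.

\vskip .3cm
\noindent\emph{Key words:} Artin groups, double cosets, t-structures,
spherical twists
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Double cosets}
Let $G$ be the Artin group of a Coxeter matrix on a finite set $S$. Each
$I\subseteq S$ generates a \emph{standard parabolic subgroup} $G_I$, and the
conjugates of these are the \emph{parabolic subgroups}. The cosets of the $G_I$
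are the building blocks of the Artin and Deligne complexes, and a double coset
$G_JgG_I$ records the relative position of two of them. The \emph{double coset
problem} asks for an algorithm which decides, given words for $g$ and $h$,
whether $h\in G_JgG_I$.

In a Coxeter group this is easy, because a parabolic double coset has a unique
shortest element and one finds it greedily. For Artin groups even the case
$I=J=\emptyset$, which is the word problem, has a long history. It was solved
in spherical type in \cite{BS,De}, in type FC in \cite{Al}, in Euclidean type
in \cite{MS}, and for diagrams without $A_3$ or $B_3$ subdiagrams in
\cite{BCHMR}. The case $J=\emptyset$ is the membership problem for $G_I$. When
both subgroups are non-trivial there are two unknowns, each ranging over an
infinite group, and a membership test gives no bound on the search. For braid
groups the double coset problem was solved by Kalka, Teicher and Tsaban
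\cite{KTT}. We know of no earlier solution for general Artin groups.

\begin{theoremalpha}[Theorem~\ref{main}]\label{A}
There is an algorithm which, given a Coxeter matrix on a finite set $S$,
subsets $I,J\subseteq S$ and words for $g,h\in G$, decides whether
$h\in G_JgG_I$. It also computes a finite generating set for
$G_I\cap g^{-1}G_Jg$.
\end{theoremalpha}

All labels, finite or infinite, are allowed. By conjugating, one obtains the
same statement for arbitrary parabolic subgroups.

Two recent preprints of OpenAI prove that every Artin group satisfies the
$K(\pi,1)$ conjecture \cite{O1} and that intersections of parabolic subgroups
are parabolic \cite{O2}. The proof of Theorem~\ref{A} uses neither result.
Combining it with the second gives the following.

\begin{theoremalpha}[Corollaries~\ref{intersection} and~\ref{simultaneous}]
The intersection of two parabolic subgroups can be computed in the form
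$cG_Kc^{-1}$. Moreover, one can decide whether two finite tuples of standard
parabolic cosets lie in the same orbit of a given standard parabolic subgroup.
\end{theoremalpha}

In particular, one can decide whether two tuples of simplices of the Artin
complex are $G$-equivalent.

\subsection{Orbits of spherical twists}
The group $G$ acts by spherical twists on the objects of a Calabi--Yau-$2$
category, in which there is an object $F$ with stabiliser $G_J$. So we must
decide whether $F\cdot g$ and $F\cdot h$ lie in the same $G_I$-orbit. There are
two steps.
\begin{itemize}
\item If $I$ is spherical then, by Proposition~\ref{finite}, the objects of an
orbit with cohomology in a fixed range of degrees form a finite set. The lattice
structure of $G_I$ shows that this set is connected under twists, so it can be
listed.
\item If $I$ is not spherical we minimise a height built from the top
cohomology. By Theorem~\ref{minimal} minima can be recognised locally, and they
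all lie in one coset of a smaller parabolic subgroup. This lets us shrink $I$.
\end{itemize}

Several ingredients come from earlier work. The categorical action is that of
\cite{HK,ST}. We treat arbitrary labels by unfolding, as in \cite{Cr,Pa}; see
\cite{HL} for a version using fusion categories. Extreme cohomology was related
to Garside theory in \cite{BT}. For Dynkin quivers, the compatibility of the
lattice of tilts with inclusion of aisles is proved in \cite{QW}, and
Lemma~\ref{joins} is a relative form of this. Lemma~\ref{polytope} is a version
of the description of Harder--Narasimhan polytopes in \cite{BKT}. The proof of
Proposition~\ref{finite} is an asymptotic version of the amplitude reduction in
\cite{BDL,HW}.

Our closest debt is to \cite{O1}. From it we take the framing vertex, and the
idea of ordering spherical cosets by harmonic extensions of cohomological
multiplicities. Proposition~\ref{lower} and Lemmas~\ref{chains},
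\ref{stabiliser} and~\ref{cap} have counterparts there, and we claim no priority
for the word or membership problems. We need the height theory for an arbitrary
object and an arbitrary parabolic subgroup, so we give complete proofs. Ties
between heights are handled by Proposition~\ref{ties}, which needs no rigidity
assumption.

\section{Preliminaries}

Throughout, $(m_{st})$ is a Coxeter matrix on a finite set $S$, and
$J\subseteq S$. We put $\widehat S=S\sqcup\{o\}$, with $m_{os}=2$ for $s\in J$
and $m_{os}=3$ for $s\in S\setminus J$.

\subsection{Coxeter diagrams}
Distinct $s,t\in\widehat S$ are \emph{adjacent} if $m_{st}\geq3$. For
$T\subseteq S$ let $\partial T$ be the set of elements of
$\widehat S\setminus T$ adjacent to an element of $T$. Let $E$ be the real vector
space with basis $(\alpha_s)_{s\in\widehat S}$ and symmetric form
\[
(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st}).
\]
We write $y_s$ for the coordinates of $y\in E$, and inequalities between vectors
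are coordinatewise. Let $E_T$ be the span of the $\alpha_t$ with $t\in T$. The
set $T$ is \emph{spherical} if the Coxeter group $W_T$ is finite, equivalently if
the form is positive definite on $E_T$ \cite[V, \S4.8]{Bo}. In that case let
$(\omega_t)_{t\in T}$ be the dual basis of $E_T$. Its non-negative combinations
are the \emph{dominant} vectors.

\begin{lemma}\label{PF}
Suppose $y\in E$ satisfies $(y,\alpha_t)\geq0$ for all $t\in T$.
\begin{enumerate}
\item If $T$ is spherical and $y_s\geq0$ for all $s\notin T$, then $y\geq0$.
\item Suppose $T$ is connected and $y\geq0$. If $(y,\alpha_t)>0$ for some
$t\in T$, or $y_s>0$ for some $s\in\partial T$, then $T$ is spherical.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y'=\sum_{t\in T}y_t\alpha_t$. In both cases
$(y',\alpha_t)\geq(y,\alpha_t)\geq0$ for $t\in T$. For (1), write $y'=y^+-y^-$
with $y^\pm\geq0$ of disjoint supports. Then $0\leq(y',y^-)\leq-(y^-,y^-)$, so
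$y^-=0$. For (2), the least eigenvalue $\lambda$ of the Gram matrix of $T$ has a
positive eigenvector $z$, by the Perron--Frobenius theorem. Some
$(y',\alpha_t)$ is positive, so $\lambda\sum_t y_tz_t=(y',z)>0$ and hence
$\lambda>0$.
\end{proof}

\subsection{Artin groups}
The group $G$ has generators $S$, and relations $sts\cdots=tst\cdots$ with
$m_{st}$ letters on each side whenever $m_{st}<\infty$. The subgroup $G_T$ is the
Artin group of the submatrix on $T$ \cite{vdL}. An element $w$ of the Coxeter
group has a positive lift $\ol w$, given by any reduced word.

Suppose $T$ is spherical. Order each coset of $G_T$ by setting $g\leq h$ when
$g^{-1}h$ is represented by a positive word in $T$. By \cite{BS,De} this is a
lattice. The join of the elements $gt$, for $t\in T$, is $g\Delta_T$, where
$\Delta_T$ is the lift of the longest element of $W_T$. The interval
$[1,\Delta_T]$ consists of the lifts $\ol w$ with $w\in W_T$.

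\subsection{Spherical twists}
Let $\Gamma$ be a finite simple graph. Regard its zigzag algebra \cite{HK} over
$\mathbb F_2$, graded by path length, as a dg algebra with zero differential. Let
$\D$ be the triangulated category generated by its indecomposable projectives
$S_v$, for $v\in\Gamma$. We recall some standard facts; see \cite{ST,BT,BDL}.

The category $\D$ is Calabi--Yau-$2$, and $\Hom^\bullet(S_v,S_v)$ has a basis
in degrees $0$ and $2$. For $u\neq v$ the space $\Hom^\bullet(S_u,S_v)$ is
one-dimensional in degree $1$ if $u$ and $v$ are adjacent, and is zero otherwise.
So the Euler form $\chi$ is the Cartan form of $\Gamma$. The $S_v$ are the simple
objects of the heart $\A$ of a bounded t-structure, and $\A$ is a length
category. We write $H^j$ for cohomology and $\hom=\dim\Hom$. The objects with
cohomology in degrees between $l$ and $k$ form $\D^{[l,k]}$.

The twist $\tau_v$ and its inverse are auto-equivalences fitting into triangles
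\begin{equation}\label{twist}
\Hom^\bullet(S_v,X)\otimes S_v\to X\to\tau_vX,\qquad
\tau_v^{-1}X\to X\to\Hom^\bullet(X,S_v)^*\otimes S_v.
\end{equation}
We have $\tau_vS_v\cong S_v[-1]$, and $\tau_u\tau_vS_u\cong S_v$ when $u$ and $v$
are adjacent. The twists satisfy the braid relations. Thus $X\cdot v=\tau_vX$
defines a right action of the Artin group of $\Gamma$ on isomorphism classes,
which induces the reflection representation on the Grothendieck group.
Dualising and reversing paths gives a contravariant auto-equivalence of $\D$. It
fixes each $S_v$ and exchanges $\tau_v$ with $\tau_v^{-1}$.

All of this is effective. Objects are finite twisted complexes over a finite
algebra, so one can compute twists and test objects for isomorphism. After
cancelling the invertible entries of the differential, the number of summands
$S_v[-j]$ is the multiplicity $[H^jX:S_v]$, and the summands with $j\leq k$ form
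the truncation $X_{\leq k}$.

\begin{lemma}\label{rankone}
Let $X\in\D$ and $N\in\A$.
\begin{enumerate}
\item For $u\neq v$, applying $v^{\pm1}$ does not change $[H^jX:S_u]$.
\item $N\cdot v\in\D^{[0,1]}$, and its $H^1$ is a sum of $\hom(N,S_v)$ copies of
$S_v$.
\item $N\cdot v^{-1}\in\D^{[-1,0]}$, and its $H^{-1}$ is a sum of $\hom(S_v,N)$
copies of $S_v$.
\item If $\Hom(N,S_v)=0$ then $H^0(N\cdot v^{-1})\to N$ is surjective.
\item If $X$ and $X\cdot v$ lie in $\D^{\leq k}$ then $\Hom(H^kX,S_v)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1)--(4) take the long exact sequences of \eqref{twist}. Use
Calabi--Yau duality, and the facts that $\Hom(S_v,N)\otimes S_v\to N$ is
injective and $N\to\Hom(N,S_v)^*\otimes S_v$ is surjective. For (5),
\[
\Hom(H^kX,S_v)=\Hom(X,S_v[-k])=\Hom(X\cdot v,S_v[-k-1])=0.\qedhere
\]
\end{proof}

Thus a positive word $p$ preserves $\D^{\geq k}$, and $p^{-1}$ preserves
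$\D^{\leq k}$. The functor $H^0(-\cdot p^{-1})$ is right exact on $\A$, and
\begin{equation}\label{top}
H^k(X\cdot p^{-1})\cong H^0\big((H^kX)\cdot p^{-1}\big)
\quad\text{for }X\in\D^{\leq k}.
\end{equation}

\begin{lemma}\label{labels}
Let $w$ be in the Coxeter group of $\Gamma$. If $\ell(wv)>\ell(w)$ then
$S_v\cdot\ol w^{-1}\in\A$.
\end{lemma}
\begin{proof}
Induct on $\ell(w)$. If $w\neq1$, choose $u$ with $\ell(wu)<\ell(w)$, and write
$w=w'w''$ with $w'$ shortest in $wW_{\{u,v\}}$. Either $w''=u$, or $u$ and $v$ are
adjacent and $w''=vu$. In each case $S_v\cdot\ol{w''}^{\,-1}$ is in the extension
closure of $S_u$ and $S_v$. By induction $\ol{w'}^{\,-1}$ sends both of these
into $\A$.
\end{proof}

\subsection{Unfolding}
We now choose $\Gamma$. For each pair $e=\{s,t\}\subseteq\widehat S$, let $\Pi_e$
be the path on $\{1,\ldots,m_e-1\}$ if $m_e=m_{st}$ is finite, and a triangle
otherwise. The vertices of $\Gamma$ are the pairs $(s,p)$ with $s\in\widehat S$
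and $p\in\prod_e\Pi_e$. We say that $(s,p)$ lies \emph{over} $s$. For $s\neq t$,
join $(s,p)$ to $(t,q)$ when $p$ and $q$ differ only at $e=\{s,t\}$, and $p_e$ is
adjacent to $q_e$. An object is \emph{supported on} $T$ if all simple factors of
its cohomology lie over $T$.

Let $s\in S$ act as the product of the commuting twists at the vertices over
$s$. If $m=m_{st}<\infty$, the subgraph over $\{s,t\}$ is a disjoint union of
diagrams $A_{m-1}$, each with its bipartite colouring. These have Coxeter number
$m$. So both alternating products of length $m$ give reduced words for the
longest element of this subgraph \cite[V, \S6, Ex.~2]{Bo}. We obtain a right
action of $G$. The simple objects over $s$ are mutually orthogonal, so
Lemma~\ref{rankone} also holds for $s$, with all the vertices over $s$ taken
together.

Put $\mu(p)=\prod_{m_e<\infty}\sin(\pi p_e/m_e)>0$, and define a homomorphism
from the Grothendieck group to $E$ by $\dv S_{(s,p)}=\mu(p)\alpha_s$. The sum of
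$\mu$ over the neighbours of $(t,q)$ lying over $s$ is
$2\cos(\pi/m_{st})\mu(q)$. Hence
$\sum_p\mu(p)\chi(S_{(s,p)},X)=(\dv X,\alpha_s)$, and so
\begin{equation}\label{class}
\dv(X\cdot s^{\pm1})=s(\dv X).
\end{equation}

If $T$ is spherical then the subgraph $\Gamma_T$ over $T$ is a union of Dynkin
diagrams. Indeed, $y=\sum_t\omega_t\geq0$, and the vector with coordinates
$y_t\mu(p)$ on $\Gamma_T$ has Cartan pairing $\mu(p)>0$ with the vertex $(t,p)$.
So Lemma~\ref{PF}(2), applied to the diagram $\Gamma$, covers each component.

\section{Spherical parabolic subgroups}

In this section $T\subseteq S$ is spherical.

\subsection{Joins and tilts}

\begin{lemma}\label{joins}
For any $X\in\D$ and $k\in\mathbb Z$, the set
$U=\{g\in G_T:X\cdot g\in\D^{\leq k}\}$ is downward closed and closed under
joins.
\end{lemma}
\begin{proof}
It is downward closed by Lemma~\ref{rankone}(3). Suppose $gs,gt\in U$, and put
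$Y=X\cdot g$ and $\Delta=\Delta_{\{s,t\}}$. By Lemma~\ref{rankone}(5),
$\Hom(Y,M[-j])=0$ whenever $j\geq k$ and $M\in\A$ is supported on $\{s,t\}$. Let
$v$ lie over $s$ or $t$. The longest element of the subgraph over $\{s,t\}$ has
a reduced word ending in $v$. So by Lemma~\ref{labels} we have
$S_v\cdot\Delta^{-1}\cong M[1]$ for such an $M$. Therefore
$\Hom(Y\cdot\Delta,S_v[-j])=0$ for $j>k$. If the top cohomology of $Y\cdot\Delta$
were in a degree $j>k$ then it would be supported on $\{s,t\}$, and would have
such an $S_v$ as a quotient. Hence $g\Delta\in U$.

Now let $z\leq u,u'$ with $u,u'\in U$. We show $u\vee u'\in U$ by induction on
the length of $z^{-1}(u\vee u')$. This is clear if $z$ is $u$ or $u'$. Otherwise
choose $s,t\in T$ with $zs\leq u$ and $zt\leq u'$. We have seen that
$y=zs\vee zt\in U$. Induction with the lower bound $zs$ gives $u\vee y\in U$.
Induction with the lower bound $zt$ then gives
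$u\vee u'=(u\vee y)\vee u'\in U$.
\end{proof}

Taking $X\in\A$ and $k=1$ gives the first of the inclusions
\begin{equation}\label{tilt}
\A\cdot\ol w\subseteq\D^{[0,1]},\qquad
\A\cdot\ol w^{-1}\subseteq\D^{[-1,0]}\qquad(w\in W_T).
\end{equation}
The second follows by passing to orthogonal complements.

For $N\in\A$ define a convex, positively homogeneous function on $E_T$ by
\[
\varphi_N(\xi)=\max\{(\dv N/N',\xi):N'\subseteq N\text{ is supported on }T\}.
\]

\begin{lemma}\label{polytope}
Let $w\in W_T$. There is a subobject $N'\subseteq N$, supported on $T$, with
$\dv H^0(N\cdot\ol w^{-1})=w(\dv N/N')$. If $w\xi$ is dominant then
\[
\varphi_N(\xi)=\big(\dv H^0(N\cdot\ol w^{-1}),w\xi\big).
\]
\end{lemma}
\begin{proof}
Write $M^j=H^j(N\cdot\ol w^{-1})$. By \eqref{tilt} there is a triangle
$(M^{-1}\cdot\ol w)[1]\to N\to M^0\cdot\ol w$, with outer terms in $\D^{[-1,0]}$
and $\D^{[0,1]}$. The long exact sequence shows that both lie in $\A$. The first
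is supported on $T$ by Lemma~\ref{rankone}(1), and by \eqref{class} it is the
required $N'$.

Now let $N''\subseteq N$ be any subobject supported on $T$. Right exactness and
\eqref{tilt} give
\[
\dv M^0\geq\dv H^0\big((N/N'')\cdot\ol w^{-1}\big)\geq w(\dv N/N''),
\]
and the differences lie in $E_T$. Pairing with $w\xi$ shows that $N'$ attains
the maximum.
\end{proof}

\subsection{Orbits of bounded amplitude}

\begin{proposition}\label{finite}
Each $G_T$-orbit contains only finitely many isomorphism classes of objects of
$\D^{[l,k]}$.
\end{proposition}
\begin{proof}
Let $|X|$ be the total length of the cohomology of $X$. It is subadditive on
triangles, and $\dim\Hom^\bullet(X,Y)\leq2|X||Y|$. So a fixed product of twists
changes $|X|$ by a bounded factor. Since the field is finite, $\D^{[l,k]}$ has
finitely many objects of each size, up to isomorphism.

Given a sequence $(X_n)$ with $|X_n|\to\infty$, call a quantity \emph{small} if
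it is $o(|X_n|)$, and call a sequence of objects small if their sizes are. Call
$(X_n)$ \emph{bad} if
\begin{itemize}
\item it lies in some fixed $\D^{[l,k]}$;
\item the multiplicities at vertices outside $\Gamma_T$ are small;
\item $\dim\Hom^\bullet(X_n,X_n)=o(|X_n|^2)$.
\end{itemize}
The quantities in the last two conditions are constant on an orbit, so it is
enough to show that no sequence is bad. Badness is preserved by passing to a
subsequence, by applying a fixed product of twists at vertices of $\Gamma_T$,
and by truncating away a small part. For the rest of the proof $v$ denotes a
vertex of $\Gamma_T$, and $w$ an element of the finite Coxeter group of
$\Gamma_T$.

\emph{Claim.} Let $N_n\in\A$ have small multiplicities outside $\Gamma_T$. If
$\hom(N_n,S_v)$ is small for every $v$, then $N_n$ is small.

We show by induction on $\ell(w)$ that $Z_n=N_n\cdot\ol w\in\D^{\geq0}$ has
small cohomology in positive degrees. Suppose this holds for $w$, and
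$\ell(wv)>\ell(w)$. Up to a small error, $\hom(H^0Z_n,S_v)$ equals
\[
\hom(Z_n,S_v)=\hom(N_n,S_v\cdot\ol w^{-1}).
\]
This is small because, by Lemma~\ref{labels}, $S_v\cdot\ol w^{-1}$ is a fixed
object of $\A$ supported on $T$. Lemma~\ref{rankone}(2) completes the induction.
Now take $w$ to be the longest element $w_0$. We find that the class $w_0[N_n]$
is non-negative up to a small error. Since $w_0$ sends the positive roots of
$\Gamma_T$ to negative roots, $N_n$ is small. This proves the claim.

Suppose there is a bad sequence, and choose one with $k-l$ minimal. If $k=l$,
then positive definiteness on $\Gamma_T$ gives
$\chi(X_n,X_n)\geq\epsilon|X_n|^2$ for some $\epsilon>0$ and all large $n$. This
contradicts the third condition. So $k>l$.

Choose $w$ of maximal length such that, along some subsequence,
$X_n\cdot\ol w^{-1}$ has small cohomology in degrees below $l$. Pass to this
subsequence. Then $Y_n=(X_n\cdot\ol w^{-1})_{\geq l}$ is a bad sequence in
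$\D^{[l,k]}$. By minimality of $k-l$, its top cohomology $H^kY_n$ is not small.
By the claim we may assume that $\hom(H^kY_n,S_v)\geq\epsilon|X_n|$ for some $v$
and some $\epsilon>0$. Considering the maps which factor through sums of copies
of $S_v$, we get
\[
\hom(H^kY_n,S_v)\,\hom(S_v,H^lY_n)\leq\hom(H^kY_n,H^lY_n)=\hom(Y_n,Y_n[l-k]).
\]
Hence $\hom(S_v,H^lY_n)$ is small. By Lemma~\ref{rankone}(3),
$X_n\cdot\ol w^{-1}v^{-1}$ has small cohomology in degrees below $l$. The choice
of $w$ now forces $\ell(vw)<\ell(w)$. But then
$X_n\cdot\ol w^{-1}v\in\D^{\leq k}$, and Lemma~\ref{rankone}(5) gives
$\Hom(H^kY_n,S_v)=0$. This is a contradiction.
\end{proof}

\begin{corollary}\label{sphericalalg}
Given $X\in\D^{[l,k]}$, one can list the objects of its $G_T$-orbit which lie in
$\D^{[l,k]}$, and compute a finite generating set for its stabiliser in $G_T$.
\end{corollary}
\begin{proof}
Let $K=\{g\in G_T:X\cdot g\in\D^{[l,k]}\}$. If $g,h\in K$ then, by
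Lemma~\ref{joins}, the intervals $[g,g\vee h]$ and $[h,g\vee h]$ lie in $K$. So
$K$ is connected in the Cayley graph. Consider the graph on the objects to be
listed, with an edge labelled $t$ from $Y$ to $Y\cdot t$. It is connected, and it
is finite by Proposition~\ref{finite}. A breadth-first search from $X$ therefore
constructs it. Each element of the stabiliser is the end of a path from $1$ in
$K$, and so labels a loop at $X$. Hence the labels of a basis of loops generate
the stabiliser.
\end{proof}

\section{Heights}\label{heights}

Fix any object $X\in\D$, any subset $R\subseteq S$, and an integer $k$ for which
\[
U=U_k=\{g\in G_R:X\cdot g\in\D^{\leq k}\}
\]
is non-empty. For $g\in U$ put $d(g)=\dv H^k(X\cdot g)\geq0$.

\subsection{Cells}

\begin{definition}
A \emph{cell} is a coset $C=gG_T$ with $g\in U$ and with \emph{type}
$T\subseteq R$ spherical. Its \emph{harmonic vector} $x(C)\in E$ is defined by
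\[
x(C)_s=d(g)_s\quad(s\notin T),\qquad (x(C),\alpha_t)=0\quad(t\in T).
\]
An element $h\in C\cap U$ is \emph{low at $t$} in $C$ if $d(h)_t<x(C)_t$. The
cell is \emph{unstable} if it has a low element. A \emph{chain} is a finite
sequence of cells in which any two consecutive ones are nested.
\end{definition}

By Lemma~\ref{rankone}(1) the vector $x(C)$ does not depend on $g$, and by
Lemma~\ref{PF}(1) it is non-negative. Its coordinates lie in the number field
generated by the $\mu(p)$ and the $\cos(\pi/m_{st})$. Fix a linear form on $E$
whose coefficients are positive and linearly independent over this field. Its
value at $x(C)$ is the \emph{height} $\hgt C$. Cells of equal height have equal
harmonic vectors. Only finitely many heights lie below any bound, because the
coordinates of $d$ are sums of the numbers $\mu(p)$. In particular there are
cells of least height, which we call \emph{minimal}.

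\begin{lemma}\label{upper}
Let $B$ be a cell of type $T$, and let $P=\{t\in R:(x(B),\alpha_t)>0\}$.
\begin{enumerate}
\item If $\emptyset\neq P'\subseteq P$ then $T\cup P'$ is spherical, and the cell
of this type containing $B$ has smaller height than $B$.
\item If $C\supseteq B$ and $\hgt C<\hgt B$, then the type of $C$ meets $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
A component of $T\cup P'$ either lies in $T$, or is spherical by
Lemma~\ref{PF}(2). For the statements about heights, apply Lemma~\ref{PF}(1) to
$\pm(x(B)-x(C))$, where $C$ is the larger cell.
\end{proof}

\subsection{Local structure of a cell}
Fix a cell $C$ of type $T$, and write $x=x(C)$. For $n\in C\cap U$ put
\[
\Sigma(n)=\{n\ol w^{-1}:w\in W_T\}\subseteq C\cap U,\qquad
\varphi_n=\varphi_{H^k(X\cdot n)}.
\]
Associate to $h=n\ol w^{-1}$ the closed Weyl chamber of those $\xi\in E_T$ for
which $w\xi$ is dominant. Since $d(h)-x\in E_T$ and $x$ is orthogonal to $E_T$,
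Lemma~\ref{polytope} and \eqref{top} give
\begin{equation}\label{phi}
\varphi_n(\xi)=\sum_{t\in T}\lambda_t\,(d(h)_t-x_t)
\quad\text{when}\quad w\xi=\sum_{t\in T}\lambda_t\omega_t,\ \lambda_t\geq0.
\end{equation}
So $h$ is low precisely when $\varphi_n$ is negative somewhere on its chamber.

With the same notation, let $B_n(\xi)$ be the cell of type
$T'=\{t:\lambda_t=0\}$ containing $h$. The possible choices of $w$ form a coset
$W_{T'}w$, and their lifts lie in a single coset $G_{T'}\ol w$. So $B_n(\xi)$
depends only on $n$ and $\xi$. It contains every element of $\Sigma(n)$ whose
chamber contains $\xi$.

\begin{lemma}\label{fold}
Let $g\leq m$ in $C\cap U$, with $g\notin\Sigma(m)$. Then there are $n\leq m$,
$r\in T$ and $q\in W_T$, with $\ell(qr)>\ell(q)$ and $g=n\,\ol{qr}^{\,-1}$, such
that the element $g'=n\ol q^{-1}$ has the following properties: $d(g')\leq d(g)$,
and $g'^{-1}m$ is shorter than $g^{-1}m$.
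\end{lemma}
\begin{proof}
A positive word for $g^{-1}m$ is not reduced. Rewrite its longest reduced prefix
so that it ends in the next letter $r$. This gives $g^{-1}m=\ol q\,rr\,p$, with
$p$ positive and $\ell(qr)>\ell(q)$. Put $n=g\ol qr$. Then $g'^{-1}m=\ol qrp$.

Let $N=H^k(X\cdot n)$. Since $nr\leq m$ we have $nr\in U$. By
Lemma~\ref{rankone}(4) and (5), the map $H^0(N\cdot r^{-1})\to N$ is surjective.
Applying $H^0(-\cdot\ol q^{-1})$ and using \eqref{top} gives $d(g)\geq d(g')$.
\end{proof}

By iteration, if $g\leq m$ is low then $\Sigma(m)$ contains a low element.

\begin{proposition}\label{lower}
The cell $C$ contains a cell of smaller height if and only if it is unstable.
Any two such cells are joined by a chain of such cells.
\end{proposition}
\begin{proof}
Call such cells \emph{lower}. If $g$ is low at $t$ then $gG_{T\setminus\{t\}}$ is
lower, by Lemma~\ref{PF}(1). We say that this cell is \emph{attached} to $g$. Two
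cells attached to $g$ contain a common lower cell $gG_{T\setminus\{t,t'\}}$.
Conversely, let $B$ be lower and $g\in B\cap U$. Lemma~\ref{PF}(1), applied to
$x(B)-x$, shows that $g$ is low at some $t$ outside the type of $B$. So $B$ lies
in a cell attached to $g$. This proves the first statement. It also shows that
each low element determines a class of lower cells joined by chains, and that it
suffices to prove these classes equal.

First consider the low elements of one $\Sigma(n)$. The set $\{\varphi_n<0\}$ is
convex. It is covered by their chambers and meets each of them. If two chambers
share a point of this set, then $\varphi_n$ is negative on an extremal ray of
their common face. That ray gives a cell attached to both elements. By
connectedness, all low elements of $\Sigma(n)$ determine the same class.

Given any low $g$ and $h$, put $m=g\vee h\in U$. In Lemma~\ref{fold} the element
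$g'$ is again low, and both $g$ and $g'$ lie in $\Sigma(n)$. So we can move $g$
and $h$ into $\Sigma(m)$ without changing their classes.
\end{proof}

\begin{proposition}\label{ties}
Let $B\subseteq C$ be cells with $x(B)=x(C)$. Then $B$ is unstable if and only if
$C$ is.
\end{proposition}
\begin{proof}
A low element of $B$ is low in $C$. We prove the converse by induction on $|T|$.
Every cell between $B$ and $C$ has harmonic vector $x$, so we may assume that $B$
has type $T\setminus\{t\}$. Choose $m\in C\cap U$ above an element of $B\cap U$
and above a low element. Then $\varphi_m$ takes a negative value. We prove the
following by a second induction, on the length of $g^{-1}m$:
\begin{quote}
if $g\leq m$ and $d(g)_t=x_t$, then $gG_{T\setminus\{t\}}$ is unstable.
\end{quote}

Suppose first that $g=n\ol w^{-1}\in\Sigma(n)$ for some $n\in C\cap U$, and that
$\varphi_n(\eta)<0$ for some $\eta$. Put $\xi=w^{-1}\omega_t$, so that
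$\varphi_n(\xi)=0$. Then $\varphi_n(\xi+\epsilon\eta)<0$ for all $\epsilon>0$.
For small $\epsilon$ this point lies in a chamber containing $\xi$. So
$B_n(\xi)=gG_{T\setminus\{t\}}$ has a low element. This covers the case
$g\in\Sigma(m)$.

Otherwise take $n,r,q,g'$ from Lemma~\ref{fold}, and put
$\xi=(qr)^{-1}\omega_t$. By the previous paragraph we may assume
$\varphi_n\geq0$. Its zero set $Z$ is then a convex cone. By \eqref{phi},
\[
0\leq\varphi_n(r\xi)=d(g')_t-x_t\leq d(g)_t-x_t=\varphi_n(\xi)=0.
\]
So $\xi,r\xi\in Z$. By the second induction,
$B_n(r\xi)=g'G_{T\setminus\{t\}}$ is unstable.

If $0\neq\zeta\in Z$, then every term of \eqref{phi} vanishes at $\zeta$. So
$B_n(\zeta)$ is a proper subcell of $C$ with harmonic vector $x$. Along a
polygonal path in $Z\setminus\{0\}$ these cells form a chain. By the first
induction, if one of them is unstable then all are. So we are done if $r\xi$ can
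be joined to $\xi$ by such a path. The straight segment will do, unless $\xi$ is
a multiple of $\alpha_r$.

In that case $\varphi_n(\pm\alpha_r)=0$. Put $N=H^k(X\cdot n)$. Then
$(\dv N/N',\alpha_r)=0$ for every $N'\subseteq N$ supported on $T$. Applying this
along a composition series of $N'$ shows that $N'$ has no simple factor over $r$.
Hence $\varphi_n(\pm\omega_r)=\pm(\dv N,\omega_r)$, and so $\omega_r\in Z$. If
$\omega_r$ is not a multiple of $\alpha_r$, we use the path from $r\xi$ to $\xi$
through $\omega_r$.

Finally, if $\omega_r$ is a multiple of $\alpha_r$, then $r$ commutes with the
rest of $T$. In this case $t=r$ and $g'=gr$. If $h$ is a low element of
$g'G_{T\setminus\{r\}}$, then $hr^{-1}$ is a low element of
$gG_{T\setminus\{r\}}$.
\end{proof}

\subsection{Minimal cells}

\begin{lemma}\label{chains}
If two cells of height at most $H$ are joined by a chain, then they are joined by
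a chain of cells of height at most $H$.
\end{lemma}
\begin{proof}
Choose a chain whose greatest height $M$ is as small as possible, and suppose
$M>H$. Let $C_1,\ldots,C_r$ be a maximal run of cells of height $M$, with
neighbours $C_0$ and $C_{r+1}$. We join $C_0$ to $C_{r+1}$ below height $M$.
Doing this for every run gives a contradiction. The cells of the run share one
harmonic vector, and so share the set $P$ of Lemma~\ref{upper}.

Suppose $P\neq\emptyset$. Adding $P$ to the type of each $C_i$ gives a chain
$C_1^+,\ldots,C_r^+$ below height $M$. If $C_0\subseteq C_1$ then
$C_0\subseteq C_1^+$. If $C_0\supseteq C_1$ then the type of $C_0$ contains some
$t\in P$. Adding $t$ to the type of $C_1$ then gives a cell of height less than
$M$, contained in both $C_0$ and $C_1^+$. The other end is treated in the same
way.

Suppose $P=\emptyset$. Then $C_0\subseteq C_1$ and $C_{r+1}\subseteq C_r$, by
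Lemma~\ref{upper}(2). So $C_1$ is unstable, and by Proposition~\ref{ties} so is
every cell of the run. For $1\leq i<r$, choose a cell of height less than $M$
inside the smaller of $C_i$ and $C_{i+1}$. Proposition~\ref{lower}, applied in
each $C_i$, joins $C_0$ to $C_{r+1}$ through these cells.
\end{proof}

\begin{theorem}\label{minimal}
With $X$, $R$ and $k$ as above, the following hold.
\begin{enumerate}
\item A cell with harmonic vector $0$ meets $U_{k-1}$.
\item The set $U_k$ is connected in the Cayley graph of $G_R$.
\item A cell $B$ is minimal if and only if it is not unstable and
$(x(B),\alpha_t)\leq0$ for all $t\in R$. This condition is decidable.
\item The minimal cells have a common harmonic vector $x$. They all lie in one
left coset of $G_{R_0}$, where $R_0=\{t\in R:(x,\alpha_t)=0\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let the cell be $gG_T$, with $g\in U$. Then $H^k(X\cdot g)$ is supported on
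$T$. Apply the first part of Lemma~\ref{polytope} to the longest element of
$W_T$. It gives $d(g\Delta_T^{-1})\leq0$, so $g\Delta_T^{-1}\in U_{k-1}$.

(2) Two elements $g,h\in U_k$ are joined by a path in $U_j$ for some $j\geq k$.
Suppose $j>k$, and consider cells and heights for the degree $j$. The path gives
a chain from $\{g\}$ to $\{h\}$, and both ends have height $0$. By
Lemma~\ref{chains} we may take the whole chain to have height $0$. By (1), each
of its cells meets $U_{j-1}$. By Lemma~\ref{joins}, each of these intersections
is connected. So $g$ and $h$ are joined in $U_{j-1}$, and we repeat.

It follows that any two cells are joined by a chain.

(3) The condition is necessary by Lemma~\ref{upper}(1) and
Proposition~\ref{lower}. Conversely, suppose that $(x(B),\alpha_t)\leq0$ for all
$t\in R$, and that $B$ is not minimal. By Lemma~\ref{chains} there is a chain
$B=C_1,\ldots,C_{r+1}$ in which $C_1,\ldots,C_r$ have harmonic vector $x(B)$ and
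$C_{r+1}$ has smaller height. By Lemma~\ref{upper}(2), $C_{r+1}\subseteq C_r$. So
$C_r$ is unstable, and by Proposition~\ref{ties} so is $B$.

The inequalities concern computable algebraic numbers. To decide instability,
let $B=gG_T$ with $X\cdot g\in\D^{[l,k]}$. If $h$ is low, then $\Sigma(g\vee h)$
contains a low element $h'$. By \eqref{tilt}, $X\cdot h'\in\D^{[l-1,k]}$. So it
is enough to inspect the finite list provided by Corollary~\ref{sphericalalg}.

(4) By Lemma~\ref{chains}, any two minimal cells are joined by a chain of minimal
cells. The type of each of these is contained in $R_0$.
\end{proof}

\section{The double coset problem is solvable}

\subsection{The framing object}
Let $F$ be a simple object over $o$. For $Y\in\D$ and $s\in\widehat S$, write
$d^j_s(Y)=(\dv H^jY)_s$. By Lemma~\ref{rankone}(1), for every $g\in G$ the number
$d_o^j(F\cdot g)$ is non-zero precisely when $j=0$.

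\begin{lemma}\label{stabiliser}
The stabiliser of $F$ in $G$ is $G_J$.
\end{lemma}
\begin{proof}
No vertex over $J$ is adjacent to a vertex over $o$, so $G_J$ fixes $F$. Apply
\S\ref{heights} with $X=F$, $R=S$ and $k=0$. Every harmonic vector is at least
$\dv F$. So if $F\cdot g\cong F$ then $\{1\}$ and $\{g\}$ are both minimal cells.
Since $\dv F$ is a positive multiple of $\alpha_o$, we have $R_0=J$ in
Theorem~\ref{minimal}(4).
\end{proof}

\begin{lemma}\label{cap}
Let $X=F\cdot g$, let $R\subseteq S$, and let $k\geq0$. Suppose $d^j_s(X)=0$ for
all $j>k$ and $s\in\partial R$. Then there is $a\in G_R$ with $d^j_s(X\cdot a)=0$
for all $j>k$ and $s\in R\cup\partial R$.
\end{lemma}
\begin{proof}
Put $Q=S\setminus\partial R$. Choose $c\in G_Q$ so that the top cohomological
degree $j\geq0$ of $X\cdot c$ is as small as possible. Suppose $j>k$. Apply
\S\ref{heights} to $X\cdot c$ in degree $j$, and let $B$ be a minimal cell for
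the subset $Q$. Then $x(B)\in E_Q$, so $(x(B),\alpha_t)\leq0$ for
$t\in S\setminus Q$ as well. By Theorem~\ref{minimal}(3), $B$ is also minimal for
the subset $S$. But $F$ is in the $G$-orbit of $X\cdot c$, and $H^jF=0$. So
$x(B)=0$, and Theorem~\ref{minimal}(1) contradicts the choice of $c$.

Thus $X\cdot c\in\D^{\leq k}$. Write $c=ac'$ in
$G_Q=G_R\times G_{Q\setminus R}$. The element $c'$ does not change multiplicities
over $R\cup\partial R$, so $a$ is as required.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
There is an algorithm which, given the Coxeter matrix, subsets $I,J\subseteq S$
and words for $g,h\in G$, decides whether $h\in G_JgG_I$, and computes a finite
generating set for $G_I\cap g^{-1}G_Jg$.
\end{theorem}
\begin{proof}
Put $X=F\cdot g$ and $X'=F\cdot h$. By Lemma~\ref{stabiliser} we must decide
whether $X'$ is in the $G_I$-orbit of $X$, and compute the stabiliser of $X$ in
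$G_I$. For the second task we take $h=g$. We recurse on $|I|$.

If $I$ is spherical, choose $l$ and $k$ with $X,X'\in\D^{[l,k]}$ and use
Corollary~\ref{sphericalalg}. Otherwise let $R$ be a non-spherical component of
$I$, and put $I'=I\setminus R$, so that $G_I=G_R\times G_{I'}$. Since
$\partial R$ is disjoint from $I$, the \emph{boundary numbers} $d^j_s$, for
$s\in\partial R$, are constant on $G_I$-orbits. If they differ for $X$ and $X'$
the answer is negative. Assume that they agree.

\emph{Case 1: all boundary numbers vanish.} The simple objects over $R$ are
orthogonal to those over $\widehat S\setminus(R\cup\partial R)$. So $X$ is a
direct sum of objects supported on these two sets. It is indecomposable, and
$d_o^0(X)\neq0$, so the summand supported on $R$ is zero. Hence $G_R$ fixes $X$.
We replace $I$ by $I'$, and add $R$ to the generators of the stabiliser.

\emph{Case 2: some boundary number is non-zero.} Let $k$ be the largest degree in
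which this happens. We may assume $k\geq0$. Indeed, the automorphism
$s\mapsto s^{-1}$ of $G$ preserves each standard parabolic subgroup, and by the
duality of $\D$, applying it to $g$ and $h$ exchanges $d_s^j$ with $d_s^{-j}$.

Search for an element $a$ as in Lemma~\ref{cap}, and put
$Y=(X\cdot a)_{\leq k}$. The discarded part of $X\cdot a$ is supported away from
$R\cup\partial R$, and so is fixed by $G_R$. Therefore
\begin{equation}\label{local}
d^j_s(Y\cdot b)=d^j_s(X\cdot ab)
\qquad(b\in G_R,\ s\in R\cup\partial R,\ j\in\mathbb Z).
\end{equation}
Apply \S\ref{heights} to $Y$, $R$ and $k$. Let $M(X)\subseteq G_R$ be the union of
the sets $aB$, where $B$ runs over the minimal cells. By
Theorem~\ref{minimal}(3) we can find a minimal cell by enumeration. This gives an
element $u\in M(X)$, together with the vector $x$ and the set $R_0$ of
Theorem~\ref{minimal}(4). We have $M(X)\subseteq uG_{R_0}$.

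The vector $x$ is non-negative, and it is non-zero on $\partial R$. Since $R$ is
connected and not spherical, Lemma~\ref{PF}(2) shows that $R_0\neq R$.

Membership of $b$ in $U$ depends only on the numbers \eqref{local}, and so do
the coordinates of harmonic vectors in $R$. The remaining coordinates are the
same for all cells. So $M(X)$ is determined by the functions
$b\mapsto d_s^j(X\cdot b)$ on $G_R$, for $s\in R\cup\partial R$. It follows that
\[
M(X\cdot bc)=b^{-1}M(X)\qquad(b\in G_R,\ c\in G_{I'}).
\]
Find $u'\in M(X')$ in the same way. If $X\cdot ubc\cong X'\cdot u'$, with
$b\in G_R$ and $c\in G_{I'}$, then
\[
1\in M(X'\cdot u')=b^{-1}u^{-1}M(X)\subseteq b^{-1}G_{R_0}.
\]
So every element of $G_I$ carrying $X\cdot u$ to $X'\cdot u'$ lies in
$G_{I'\cup R_0}$. We may therefore replace $(g,h,I)$ by $(gu,hu',I'\cup R_0)$.
When $h=g$ we take $u'=u$, and the stabiliser is only conjugated by $u$.

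In both cases $|I|$ decreases, so the recursion terminates.
\end{proof}

\begin{remark}
If $h\in G_JgG_I$, then enumeration finds $b\in G_I$ with
$F\cdot gb\cong F\cdot h$. We make no claim about running time. In particular, we
have not extracted a bound from the proof of Proposition~\ref{finite}.
\end{remark}

\subsection{Intersections and tuples of cosets}
In this subsection we use the main theorem of \cite{O2}: \emph{in an Artin group
of finite rank, every intersection of parabolic subgroups is parabolic.}

\begin{corollary}\label{intersection}
Given $I$, $J$ and $g$, one can compute $c\in G$ and $K\subseteq S$ such that
$G_I\cap g^{-1}G_Jg=cG_Kc^{-1}$.
\end{corollary}
\begin{proof}
Such a pair $(c,K)$ exists by \cite{O2}. For each candidate pair,
Theorem~\ref{main} provides finite generating sets and membership tests for both
sides. So equality can be tested, and we enumerate the candidates.
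\end{proof}

\begin{corollary}\label{simultaneous}
Given $I,J_1,\ldots,J_n\subseteq S$ and $g_i,h_i\in G$, one can decide whether
some $b\in G_I$ satisfies $G_{J_i}g_ib=G_{J_i}h_i$ for all $i$.
\end{corollary}
\begin{proof}
Induct on $n$. Use Theorem~\ref{main} to decide whether the first equation has a
solution $b_1\in G_I$, and find one if so. By Corollary~\ref{intersection} we can
then compute $c$ and $K$ such that its solutions form the set $cG_Kc^{-1}b_1$.
The remaining equations become $G_{J_i}(g_ic)b'=G_{J_i}(h_ib_1^{-1}c)$, with
$b'\in G_K$.
\end{proof}

\end{document}
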